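\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Li}{{\rm Li}}
\newcommand{\Span}{{\rm Span}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\Zd}{\mathcal{Z}_\delta}
\newcommand{\bM}{\mathbf{M}}

\title{A Subspace Theorem for polylogarithms and other $G$-functions using Siegel's lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $\Li_1(a/b),\ldots,\Li_s(a/b)$ have irrationality exponent at most $2+\eps$, and satisfy together with $1$ a linear independence measure with exponent $s+\eps$, at every rational point with $0<|a|\leq b^{1-\delta}$ and $b$ large enough. Here $\delta$ and $\eps$ are arbitrarily small.

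This follows from an extension of Schmidt's Subspace Theorem to linear forms whose coefficients are values, at such points, of arbitrary $G$-functions with real algebraic coefficients.

The proof uses Siegel's lemma to construct a non-explicit polynomial in many variables. Its main new tool is a multiplicity estimate which combines features of the lemmas of Roth and Shidlovsky.
\end{abstract}

\noindent Math. Subject Classification: 11J82 (Primary), 11J87, 11J72, 11G55 (Secondary).

\section{Introduction}

The values of the polylogarithms $\Li_s(z)=\sum_{n\geq1}z^n/n^s$ at rational points, and in particular the odd zeta values, are expected to resemble almost all real numbers in two respects. They should satisfy no unexpected relation, and they should have no unexpectedly good rational approximations.

On the first question, Ap\'ery \cite{Ap} and Ball-Rivoal \cite{BR} were followed by Fischler \cite{Fi}. He proved that $1,\zeta(3),\zeta(5),\ldots,\zeta(s)$ span a space of dimension $\gg\sqrt{s/\log s}$, and obtained a similar bound for $1,\Li_1(z),\ldots,\Li_s(z)$. Fauzan \cite{Fa} then proved that $\zeta(5)$ is irrational. According to \cite{Xi}, a formal development by OpenAI now contains a general theorem on periods, including the algebraic independence of odd zeta values. The statements reported there are qualitative, and we do not use them.

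This paper is about the second question. For $s=1$ optimal exponents are known: the method of \cite{OAI}, which shows that $\pi$ has irrationality exponent $2$, has been extended to logarithms of rational numbers \cite{Ch26}. For $s\geq2$, and for general $G$-functions, one works at points $z=a/b$ close to $0$. Independence results hold in a wide range, which includes $|a|\leq b^{1-\delta}$ for any fixed $\delta>0$ (Bombieri \cite{Bo}, Andr\'e \cite{An}). Exponents within $\eps$ of the optimal ones come from explicit Pad\'e approximants \cite{Ni,Ha} or from non-explicit ones \cite{Ch84,CC,Zu}. To our knowledge, these require $|a|$ to be at most a small power of $b$, with an exponent that tends to $0$ with $\eps$. We obtain such exponents in the whole range $|a|\leq b^{1-\delta}$.

For $0<\delta<1$, let $\Zd$ be the set of fractions $z=a/b$ in lowest terms with $0<|a|\leq b^{1-\delta}$. We write $\|\cdot\|$ for the sum of the absolute values of the coordinates of a vector, or of the coefficients of a polynomial.

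\begin{Th}\label{th1}
Let $s\geq1$ and $\delta,\eps\in(0,1)$. For any $z=a/b\in\Zd$ with $b$ large enough in terms of $s,\delta,\eps$, all but finitely many $x\in\Z^{s+1}$ satisfy
$$|x_0+x_1\Li_1(z)+\cdots+x_s\Li_s(z)|\,\prod_{k=1}^s\max(1,|x_k|)\geq\|x\|^{-\eps}.$$
Moreover $|\Gamma(\Li_k(z))|\geq\|\Gamma\|^{-d-\eps}$ for $1\leq k,d\leq s$ and all but finitely many $\Gamma\in\Z[T]$ of degree at most $d$.
\end{Th}

For instance, if $z\in\Q$ and $0<|z|<1$, the irrationality exponent of $\Li_s(z^j)$ tends to $2$ as $j\to\infty$. Theorem \ref{th1} is a consequence of the following result, in which no independence assumption is made on the functions and nothing is assumed about their differential equations.

\begin{Th}\label{th2}
Let $f_1,\ldots,f_r$ be $G$-functions with real algebraic coefficients, $n\geq2$, and $\delta,\eps\in(0,1)$. There exists $b_0$ with the following property. Let $z=a/b\in\Zd$ with $b\geq b_0$, and let $L_1,\ldots,L_n$ be linearly independent linear forms in $n$ variables, with coefficients in $\Span_\Q(1,f_1(z),\ldots,f_r(z))$. Then the non-zero $x\in\Z^n$ such that
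\begin{equation}\label{eqsub}
|L_1(x)\cdots L_n(x)|<\|x\|^{-\eps}
\end{equation}
lie in finitely many proper subspaces of $\Q^n$.
\end{Th}

When the $f_k$ are constants, this is Schmidt's Subspace Theorem \cite{Sc}. As in that theorem, the subspaces are not effectively determined.

\begin{Cor}\label{cor}
Let $f_1,\ldots,f_r,\delta,\eps$ be as above, and let $z=a/b\in\Zd$ with $b$ large enough. If $1,f_1(z),\ldots,f_r(z)$ are linearly independent over $\Q$, then all but finitely many $x\in\Z^{r+1}$ satisfy
$$|x_0+x_1f_1(z)+\cdots+x_rf_r(z)|\,\prod_{k=1}^r\max(1,|x_k|)\geq\|x\|^{-\eps}.$$
In any case, each $f_k(z)$ is either rational or has irrationality exponent at most $2+\eps$.
\end{Cor}

These results fall short of what is conjectured. They do not reach the points $z=\pm1$, so they say nothing about odd zeta values. At a given point they give the exponent $2+\eps$, and not $2$.

\bigskip

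Classical proofs start from Pad\'e approximants of degree $L$ which vanish at $0$ to order $T$. Evaluation at $a/b$ costs $b^L$ and gains $|a/b|^T$. The ratio $T/L$ is imposed by the number of functions, so that the exponent is nearly optimal only if $|a/b|$ is nearly $1/b$.

We use instead many solutions of \eqref{eqsub} of very different sizes, as Roth \cite{Ro} and Schmidt did, and we let all of them share one variable $t$. The law of large numbers then makes $T/L$ as large as we wish. The idea of sharing a variable, and that of truncating power series separately for each solution, come from \cite{OAI} (see also \cite{CC26}). As in \cite{Fi}, the auxiliary object is given by Siegel's lemma, and the difficulty is to extract a non-zero number from it. We do this by exploiting the height of the point $a/b$: the coefficients of our polynomial are at most $e^{cL}$ with $c$ independent of $b$, and this is too small for it to vanish much at $t=a/b$.

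\bigskip

Section \ref{sec2} collects adaptations of classical tools. The multiplicity estimate is proved in \S\ref{sec3}, and the results above are deduced in \S\ref{sec4}.

\section{Diophantine tools}\label{sec2}

We fix $f_1,\ldots,f_r,n,\delta,\eps$ as in Theorem \ref{th2}. Constants may depend on these data. They are independent of $z$ and of the forms $L_j$ unless we say otherwise.

\subsection{Siegel's lemma and $G$-functions}\label{ssG}

Siegel's lemma asserts that $E$ homogeneous linear equations in $U>E$ unknowns, with integer coefficients bounded by $B\geq1$, have a non-zero integer solution bounded by $(UB)^{E/(U-E)}$. We also use the Mahler measure $\mathsf M$. It is multiplicative, and a non-zero polynomial $R$ with integer coefficients satisfies
\begin{equation}\label{eqmahler}
1\leq\mathsf M(R)\leq\|R\|\leq2^{\sum\deg R}\,\mathsf M(R),
\end{equation}
where $\sum\deg R$ is the sum of the partial degrees.

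A $G$-function is a series $\sum a_jt^j$ with algebraic coefficients, solution of a non-zero linear differential equation over $\overline\Q(t)$, such that the conjugates of $a_j$ and a common denominator of $a_0,\ldots,a_j$ are at most $C^{j+1}$ for some $C$.

Consider a system $y'=Ay$ over $\Q(t)$. Let $v\in\Z[t]\setminus\{0\}$ be such that $vA$ has entries in $\Z[t]$, and define $A_l$ by $y^{(l)}=A_ly$. {\em Galochkin's condition} asks for positive integers $D_j\leq C^{j+1}$ such that $D_jv^lA_l/l!$ has entries in $\Z[t]$ for $l\leq j$. Increasing $C$, these entries then have degree at most $Cl$ and norm at most $C^{j+1}$. By the Chudnovskys' theorem, this condition holds if some solution consists of $G$-functions linearly independent over $\Q(t)$. It is preserved by direct sums and by duality. For these facts see \cite[Chapters IV and VI]{An} or \cite[Chapters VII and VIII]{DGS}.

Let $\K\subset\R$ be a number field containing the coefficients of the $f_k$. The coordinates of the $f_k$ in an integral basis of $\K$ are $G$-functions in $\Q[[t]]$. Form a column vector $\varphi=(\varphi_1,\ldots,\varphi_N)$ from $\varphi_1=1$ and, for each non-zero coordinate, its derivatives of order less than that of its minimal equation. Then $f_k=\omega_k\varphi$ for a row vector $\omega_k\in\mathcal O_\K^N$. Moreover $\varphi'=A\varphi$, where this system and its dual satisfy Galochkin's condition.

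For $z=a/b\in\Zd$ with $b\geq2$ and $v(z)\neq0$, let $Y$ be the matrix solution near $z$ of
$$Y'=-YA,\qquad Y(z)=I.$$
Write $Y(z+w)=\sum_lY_lw^l$. Galochkin's condition for the dual system provides $C_1\geq1$, integers $D_j\leq C^{j+1}$, and an integer $1\leq B\leq b^{C_1}$ depending on $z$, such that
\begin{equation}\label{eqY}
D_jB^lY_l\in M_N(\Z)\ \mbox{ for }l\leq j,\qquad\mbox{the entries of $Y_l$ have modulus at most }b^{C_1l}.
\end{equation}
For an $N\times N$ matrix of variables $X$, put $F_k(t,X)=\omega_kX\varphi(t)$. If $b$ is large then $\varphi$ converges near $z$, and $Y\varphi$ is constant. Hence
\begin{equation}\label{eqF}
F_k(t,Y(t))=f_k(z)\quad\mbox{for $t$ near $z$.}
\end{equation}

\subsection{A Liouville inequality}\label{ssL}

We need a crude measure whose exponent does not depend on $z$. It follows from the method of Siegel and Galochkin \cite{Ga}.

\begin{Lem}\label{lemL}
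For any $D\geq1$ there is $C_0$ with the following property. If $z\in\Zd$ with $b$ large enough, and $\Gamma\in\Z[T_1,\ldots,T_r]$ has degree at most $D$, then $|\Gamma(f_1(z),\ldots,f_r(z))|$ is either $0$ or $\gg_z\|\Gamma\|^{-C_0}$.
\end{Lem}

\begin{proof}
Let $S$ be an indeterminate. Noether normalization provides integer linear combinations $\psi_0=1,\psi_1,\ldots,\psi_e$ of the $\varphi_j$, such that the $S\psi_j$ are algebraically independent over $\Q(t)$ and the graded domain $\Q(t)[S\varphi_1,\ldots,S\varphi_N]$ is finite over $\Q(t)[S\psi_0,\ldots,S\psi_e]$. Write $\psi=(\psi_1,\ldots,\psi_e)$. We claim that for any $D'$ there is $C'$ such that, for $b$ large,
\begin{equation}\label{eqpsi}
|G(\psi(z))|\gg_z\|G\|^{-C'}\quad\mbox{for all non-zero $G\in\Z[T_1,\ldots,T_e]$ of degree at most $D'$.}
\end{equation}
This implies the lemma. Indeed, if the coefficients of $\Gamma$ are indeterminates, then $\Gamma(f)$ satisfies a monic equation whose coefficients are polynomials over $\Q(t)$ in $\psi$ and these indeterminates. Specialize it. If $\Gamma(f(z))\neq0$, the last non-zero coefficient is $\ll_z|\Gamma(f(z))|\,\|\Gamma\|^{O(1)}$, and \eqref{eqpsi} bounds it from below.

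To prove \eqref{eqpsi} we may assume $e\geq1$. Let $\varpi_1=1,\ldots,\varpi_u$ be products of at most $k_0$ functions $\varphi_j$ which form a basis of $\Q(t,\varphi)$ over $\Q(t,\psi)$. The products of $k$ functions $\varphi_j$ span a $\Q(t)$-space, stable under derivation, of dimension $\ell\sim uk^e/e!$ as $k\to\infty$. Complete the functions $\varpi_i\psi^\alpha$, $|\alpha|\leq k-k_0$, by such products to a basis $g=(g_1,\ldots,g_\ell)$ with $g_1=1$. The functions $G(\psi)\varpi_i\psi^\alpha$ with $|\alpha|\leq k-k_0-D'$ are $\ell-\ell'$ independent integer linear forms in $g$, where $\ell'=o(\ell)$. Fix $k$ such that $\delta(\ell-2)\geq4\ell'+1$.

The system satisfied by $g$ has a denominator $v_g$ and satisfies Galochkin's condition. Let $\eta>0$ be small in terms of this system, and let $L$ be large. Siegel's lemma gives a non-zero $p\in\Z[t]^\ell$, of degree at most $L$ and norm at most $C^L$, with $\ord_0(p\cdot g)\geq(\ell-\eta)L$. Put $J=\lfloor\eta L\rfloor+C$ and define $p_j$ for $j\leq J$ by $p_j\cdot g=D_Jv_g^j(p\cdot g)^{(j)}/j!$, where $D_J$ refers to the system of $g$. Then $p_j\in\Z[t]^\ell$ has degree at most $3L$ and norm at most $C^L$, after increasing $C$. Also $\ord_0(p_j\cdot g)\geq(\ell-2)L$.

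By Shidlovsky's lemma \cite[Chapter 3]{Sh}, the $p_j(z)$ with $j\leq J$ span $\Q^\ell$ whenever $zv_g(z)\neq0$. For $b$ large, the integer vectors $b^{3L}p_j(z)$ have norm at most $b^{4L}$, and their scalar products with $g(z)$ are at most $b^{4L-\delta(\ell-2)L}$. Choose $\ell'$ of them which form a non-zero determinant with the $\ell-\ell'$ forms above. Since $g_1=1$, a column operation yields
$$1\ll_z\|G\|^\ell\,b^{4\ell'L}\big(|G(\psi(z))|+b^{-\delta(\ell-2)L}\big).$$
Taking $b^L$ to be $\|G\|^\ell$ times a large factor bounded in terms of $z$, we obtain \eqref{eqpsi}.
\end{proof}

\subsection{From solutions to hyperplanes}

This subsection is Schmidt's reduction \cite[Chapter VI]{Sc}, with Lemma \ref{lemL} in place of Liouville's inequality. For a rational hyperplane $\calH$, let $h(\calH)$ be the logarithm of the largest absolute value of a coordinate of a primitive normal vector.

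\begin{Lem}\label{lemH}
There are $\gamma\in(0,1)$ and $C_2\geq1$ with the following property. Let $b$ be large, and assume that the conclusion of Theorem \ref{th2} fails for $z$ and $L_1,\ldots,L_n$. Then there is $p\in\{1,\ldots,n-1\}$ such that the following holds for arbitrarily large $q$, with $M=\binom np$ and $\bM$ the $p$-th exterior power of the matrix of the $L_j$. There are reals $\mu_1,\ldots,\mu_M$ and independent vectors $h_1,\ldots,h_{M-1}\in\Z^M$, spanning a hyperplane $\calH$, such that for all $J$ and $l$,
\begin{equation}\label{eqH}
\sum_{J=1}^M\mu_J=0,\qquad|\mu_J|\leq C_2q,\qquad|(\bM h_l)_J|\leq e^{\mu_J-\gamma q},\qquad h(\calH)\geq\gamma q.
\end{equation}
\end{Lem}

\begin{proof}
Here the constants in $\ll$ may depend on $z$ and the $L_j$. Choose a sequence of solutions $x$ of \eqref{eqsub} such that each proper subspace of $\Q^n$ contains only finitely many terms. Put $q=\log\|x\|$. We may assume that no $L_j(x)$ vanishes. Let $\Pi$ be the parallelepiped of all $y\in\R^n$ with $|L_j(y)|\leq a_j$ for all $j$, where
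$$a_j=|L_j(x)|\,|L_1(x)\cdots L_n(x)|^{-1/n}.$$
Let $\lambda_1\leq\cdots\leq\lambda_n$ be its successive minima, attained at $g_1,\ldots,g_n$. By Lemma \ref{lemL}, all $|\log a_j|$ and hence all $|\log\lambda_j|$ are at most $Cq$ for large $q$. We have $x\in e^{-\eps q/n}\Pi$ and $\lambda_n\gg1$. Thus there is $k<n$ such that
$$x\in S:=\Span(g_1,\ldots,g_k)\quad\mbox{and}\quad\lambda_k/\lambda_{k+1}\ll e^{-\eps q/n^2}.$$
We may assume that $k$ is constant. Put $p=n-k$.

Let $\nu_1\leq\cdots\leq\nu_M$ be the minima of the parallelepiped $|(\bM y)_J|\leq a_J$, where the $a_J$ are the corresponding products of $p$ numbers $a_j$. By Mahler's theorem on compound bodies \cite[Chapter IV]{Sc}, they are, up to bounded factors, the products of $p$ of the $\lambda_j$. In particular $\nu_{M-1}/\nu_M\ll\lambda_k/\lambda_{k+1}$. It follows that for large $q$ the first $M-1$ minimal vectors span
$$\calH=\{y:\ g_1\wedge\cdots\wedge g_k\wedge y=0\}.$$

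Put $\rho_j=\rho/\nu_j$ for $j<M$ and $\rho_M=\rho/\nu_{M-1}$, with $\rho$ such that $\prod\rho_j=1$. Then $\rho^M\ll\nu_{M-1}/\nu_M$. The $\rho_j$ are non-increasing and the $\rho_j\nu_j$ are non-decreasing. Davenport's lemma \cite[Chapter IV]{Sc} therefore gives a permutation $\pi$ such that the parallelepiped
$$|(\bM y)_J|\leq a_J/\rho_{\pi(J)}=:e^{\mu_J}$$
has minima $\asymp\rho_j\nu_j$, and every integer vector outside $\calH$ has norm $\gg\rho_M\nu_M$ with respect to it. Its first $M-1$ minimal vectors $h_l$ thus span $\calH$, and satisfy the first three conditions of \eqref{eqH} for some $\gamma=\gamma(n,\eps)$.

A primitive normal vector $u$ of $\calH$ is a submultiple of $h_1\wedge\cdots\wedge h_{M-1}$, so that $|({}^t\bM^{-1}u)_J|\ll e^{-\mu_J-\gamma q}$. Up to a fixed factor, these numbers are integer polynomials of bounded degree in the $f_k(z)$, of norm $\ll\|u\|$. Suppose that $h(\calH)\leq\gamma q/(2C_0)$. Then Lemma \ref{lemL} shows that, for large $q$, they vanish for all $J$ in $\Sigma=\{J:\mu_J\geq0\}$.

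For each set $\Sigma$ arising in this way, fix one non-zero integer vector $u_\Sigma$ with this vanishing property. Then
$$u_\Sigma\cdot h_l=\sum_{J\notin\Sigma}({}^t\bM^{-1}u_\Sigma)_J(\bM h_l)_J\ll e^{-\gamma q},$$
so $u_\Sigma$ is normal to $\calH$ for large $q$. Hence $\calH$, and therefore $S$, belongs to a finite set. This occurs for only finitely many terms of our sequence. Decreasing $\gamma$ completes the proof.
\end{proof}

\section{A multiplicity estimate}\label{sec3}

In this section $z=a/b\in\Zd$ satisfies $b\geq2$ and $v(z)\neq0$. Only the differential equation of $Y$ is used, and not the arithmetic properties of $G$-functions.

\subsection{Statement of the estimate}\label{ssstat}

Let $L,d_1,\ldots,d_m$ be positive integers. We consider power series in a variable $w$ of weight $1/L$, in variables of weight $1/d_i$ (said to belong to block $i$), and possibly in variables of weight $0$. The {\em index} of such a series is the least weight of a monomial occurring in it. The index is a valuation.

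Let $P\in\Z[t,X_1,\ldots,X_m,x_1,\ldots,x_m]$ be non-zero, where each $X_i$ is an $N\times N$ matrix and each $x_i$ is a vector of $M$ variables. Consider
\begin{equation}\label{eqexp}
P\big(z+w,\ Y(z+w)+\Lambda_1,\ldots,Y(z+w)+\Lambda_m,\ x_1,\ldots,x_m\big),
\end{equation}
where the entries of $\Lambda_i$ belong to block $i$. Let $\ind_0P$ be the index of \eqref{eqexp} when the $x_i$ {\em and $w$} are given weight $0$.

Now let $\calH_1,\ldots,\calH_m$ be hyperplanes of $\Q^M$. Choose a basis $(h_{i,l})_l$ of $\calH_i$ and a standard basis vector $e_i\notin\calH_i$. Substitute in \eqref{eqexp}
\begin{equation}\label{eqx}
x_i=\sum_{l=1}^{M-1}\sigma_{i,l}h_{i,l}+u_ie_i,
\end{equation}
where $\sigma_{i,l}$ has weight $0$, $u_i$ belongs to block $i$, and $w$ has weight $1/L$. The resulting index does not depend on these choices. We denote it by $\ind P$.

\begin{Prop}\label{prop}
For any $m$, $M\geq2$ and $\kappa\geq1$ there is $\Omega$, independent of $z$, with the following property. Assume that $L/d_1$ is large enough in terms of $z,m,M,\kappa$, and that
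$$\log b\geq\Omega,\qquad d_i\geq\Omega d_{i+1}\quad(i<m),\qquad d_i\,h(\calH_i)\geq\Omega L\quad(i\leq m).$$
Assume that $P$ has degree at most $L$ in $t$, has total degree at most $\kappa d_i$ in $X_i$, is homogeneous of degree $d_i$ in $x_i$, and satisfies $\log\|P\|\leq\kappa L$. Then
$$\ind P\leq\ind_0P+1.$$
\end{Prop}

The term $\ind_0P$ is needed because the entries of $Y$ may be algebraically dependent.

\subsection{Polynomials of bounded degree}

\begin{Lem}\label{lemW}
For any $D$ there is $C$ with the following property. Let $G\in\Z[t,X,c]$ have total degree at most $D$ in $(X,c)$, and let $\xi\in\Q$. If $\varrho(t)=G(t,Y(t),\xi)$ is not identically zero, then
$$\ord_z\varrho\leq C+C\,\frac{1+\deg_tG+\log\|G\|}{\log b}.$$
\end{Lem}

\begin{proof}
The monomials of degree at most $D$ in $\xi$ and the entries of $Y$ form a solution $y$ of a system $y'=\mathbf Ay$. This system is independent of $z$ and $\xi$, and $v\mathbf A$ has entries in $\Z[t]$. Write $\varrho=p_0y$ with a row vector $p_0$ over $\Z[t]$, and put $p_{k+1}=v(p_k'+p_k\mathbf A)$. Let $\ell$ be the least integer such that $p_\ell$ lies in the $\Q(t)$-span of $p_0,\ldots,p_{\ell-1}$, and let $\mathbf P$ be the matrix with these $\ell$ rows.

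As $\tilde y$ ranges over the solutions near $z$, the functions $p_0\tilde y$ satisfy an equation of order $\ell$. They span a $\C$-space of dimension exactly $\ell$, since $\mathbf P$ has rank $\ell$. So there is a fundamental matrix $\mathbf V$, with first column $y$, such that $\mathbf P\mathbf V=(W\,|\,0)$ with $W$ square of size $\ell$. The first column of $W$ consists of the functions $(v\frac d{dt})^k\varrho$ with $k<\ell$.

Since $\mathbf V^{-1}$ is holomorphic at $z$, every maximal minor $\Delta$ of $\mathbf P$ has $\ord_z\Delta\geq\ord_z\det W\geq\ord_z\varrho-\ell$. Choose $\Delta\neq0$. It lies in $\Z[t]$ and is divisible by $(bt-a)^{\ord_z\Delta}$. Therefore
$$\ord_z\Delta\cdot\log b\leq\log\|\Delta\|\leq C(1+\deg_tG+\log\|G\|).\qedhere$$
\end{proof}

\subsection{Elimination of the variables}

Let $y=(y_1,\ldots,y_e)$ be entries of $Y(z+w)$ which are algebraically independent over $\Q(w)$. Let $\xi_1,\ldots,\xi_m$ be rational numbers, and write $h$ for the logarithmic height. For each $i$ we take variables $U_i=(U_{i,1},\ldots,U_{i,e})$ and $c_i$. The index of a polynomial in $t$ and these variables is defined through the substitution
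$$t=z+w,\qquad U_i=y+\lambda_i,\qquad c_i=\xi_i+u_i,$$
where the coordinates of $\lambda_i$, and $u_i$, belong to block $i$.

\begin{Lem}\label{lemR}
For any integers $m,\kappa\geq1$ and any $\eta\in(0,1]$ there is $\Omega$, independent of $z$, with the following property. Assume that
\begin{equation}\label{eqsep}
\log b\geq\Omega,\qquad L\geq\Omega d_1,\qquad d_i\geq\Omega d_{i+1},\qquad d_i\,h(\xi_i)\geq\Omega L.
\end{equation}
Let $R\in\Z[t,U_1,c_1,\ldots,U_m,c_m]$ be non-zero, with $\deg_tR\leq\kappa L$, $\log\|R\|\leq\kappa L$, and degree at most $\kappa d_i$ in each of the variables $U_{i,j}$, $c_i$. Then $R$ has index at most $\eta$.
\end{Lem}

\begin{proof}
Order the variables other than $t$ by increasing block. We prove the lemma for polynomials in $t$ and the first $\nu$ variables, by induction on $\nu$ and for all $\kappa,\eta$ at once. If $\nu=0$, then $\ord_zR\cdot\log b\leq\log\|R\|$, so the index is at most $\kappa/\Omega$.

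Let $\nu\geq1$, let $V$ be the $\nu$-th variable, let $i$ be its block, and put $d=d_i$. Suppose that $R$ has index greater than $\eta$. Implied constants depend on $m,\kappa,\eta$.

\medskip\noindent{\bf Step 1:} Removing the factors of large multiplicity.

Call an irreducible factor $G$ of $R$ over $\Z$ {\em heavy} if it involves $V$, involves no variable of an earlier block, and has multiplicity $k>\eta d/4$. There are $O(1)$ heavy factors, each of degree $O(1)$ in the variables of block $i$. By \eqref{eqmahler} they satisfy
$$k\,(1+\deg_tG+\log\|G\|)=O(L),\qquad k\leq\kappa d.$$
If $G(z+w,y,\xi_i)\neq0$, Lemma \ref{lemW} shows that $G^k$ has index $O(d/L+1/\log b)=O(1/\Omega)$.

Otherwise $G(t,U_i,\xi_i)=0$ identically, since the $y_j$ are algebraically independent. Then $G$ is, up to sign, the primitive linear polynomial in $c_i$ with root $\xi_i$. Hence $kh(\xi_i)\leq\log\mathsf M(R)\leq\kappa L$, and $G^k$ has index $k/d\leq\kappa/\Omega$.

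Divide $R$ by the full powers of its heavy factors, and call the quotient $R_1$. For large $\Omega$ its index exceeds $3\eta/4$, and $\log\|R_1\|=O(L)$ by \eqref{eqmahler}. If $R_1$ does not involve $V$, this contradicts the induction hypothesis. We may therefore assume that it does.

\medskip\noindent{\bf Step 2:} A second polynomial.

Let $G$ be an irreducible factor of $R_1$ which involves $V$, and let $k$ be its multiplicity. If $G$ involves a variable $V'$ of an earlier block, put $\partial_G=\partial_{V'}^k/k!$. This operator lowers the index by at most $\kappa d/d_{i-1}\leq\eta/4$. Otherwise $k\leq\eta d/4$; we put $\partial_G=\partial_V^k/k!$, which again lowers the index by at most $\eta/4$. In both cases $G$ does not divide $\partial_GR_1$.

There are at most $\kappa d$ such factors. Each of them divides $\sum_Gn_G\partial_GR_1$ only when $(n_G)$ lies in a proper subspace. We can thus choose integers $0\leq n_G\leq\kappa d$ such that none of them divides $R_2=\sum_Gn_G\partial_GR_1$. Then $R_2$ has index greater than $\eta/2$, and $\log\|R_2\|=O(L)$.

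\medskip\noindent{\bf Step 3:} Taking the resultant.

Let $R'$ be the resultant of $R_1$ and $R_2$ with respect to $V$, where $R_1$ has its true degree and $R_2$ is given the formal degree $\kappa d$. Then $R'\neq0$. It is a determinant of size between $d$ and $2\kappa d$. Consequently $\deg_tR'$ and $\log\|R'\|$ are $O(dL)$, and $R'$ has degree $O(dd_j)$ in each variable of block $j$.

A resultant is unchanged when its variable is translated. We may therefore compute $R'$ from the expansions of $R_1$ and $R_2$ in the local variable attached to $V$. The column of the Sylvester matrix which corresponds to the $l$-th power of this variable has entries of index greater than $\eta/2-l/d$. Hence $R'$ has index greater than
$$\sum_{0\leq l<\eta d/2}\Big(\frac\eta2-\frac ld\Big)\geq\frac{\eta^2d}8.$$
Replace $L,d_1,\ldots,d_m$ with $dL,dd_1,\ldots,dd_m$. This preserves \eqref{eqsep} and divides all indices by $d$. Then $R'$ contradicts the induction hypothesis, applied with $\eta^2/8$ and a larger $\kappa$.
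\end{proof}

\subsection{Proof of Proposition \ref{prop}}

\noindent{\bf Step 1:} Local coordinates.

Let $Z\subset\C\times M_N(\C)$ be the Zariski closure of the graph of $Y$. It is irreducible, and it is defined over $\Q$ because $Y(z+w)$ has rational coefficients. Two choices of $z$ give matrices $Y$ which, after analytic continuation, differ by a constant left factor. So the degree of $Z$ and its dimension $e+1$ do not depend on $z$.

The vector field defined by $t'=1$, $X'=-XA$ is holomorphic near $(z,I)$. Its local flow preserves $Z$ and moves $(z,I)$ along the graph. Since the graph is Zariski dense in $Z$, it contains smooth points arbitrarily close to $(z,I)$. Hence $(z,I)$ is a smooth point, and $dt\neq0$ there.

We can thus choose $e$ entries $U$ of $X$ such that $(t,U)$ are local coordinates on $Z$. The corresponding entries $y$ of $Y(z+w)$ are algebraically independent over $\Q(w)$. Let $(z+w,\Psi(w,\lambda))$ be the point of $Z$ near $(z,I)$ at which $U=y+\lambda$. Then $\Psi$ is holomorphic and $\Psi(w,0)=Y(z+w)$.

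Each remaining entry $X^{(j)}$ satisfies on $Z$ an equation $E_j(t,U,X^{(j)})=0$. Here $E_j$ has integer coefficients, total degree at most $\deg Z$, and positive degree in $X^{(j)}$. Let $g(t,U)$ be the product of the leading coefficients of the $E_j$ with respect to the $X^{(j)}$.

\medskip\noindent{\bf Step 2:} One variable for each hyperplane.

Suppose that $\ind P>\ind_0P+1$. Choose a monomial $\Lambda^\alpha$ of weight $\ind_0P$ which occurs in \eqref{eqexp}, and put $P_1=\partial_X^\alpha P/\alpha!$. Then $\ind P_1>1$. From now on we substitute $t=z+w$ and $X_i=\Psi(w,\lambda_i)$. The polynomial $P_1$ remains non-zero, since it is non-zero at $\lambda=0$. Its index remains greater than $1$, since $\Psi(w,\lambda_i)-Y(z+w)$ vanishes at $\lambda_i=0$.

Let $(n_1,\ldots,n_M)$ be a primitive normal vector of $\calH_i$, numbered so that $|n_1|$ is maximal. Then $|n_1|$ is the least common multiple of the denominators of the $n_j/n_1$. We may therefore assume that $\xi_i=-n_2/n_1$ satisfies $h(\xi_i)\geq h(\calH_i)/M$.

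For $j=3,\ldots,M$ in turn, replace the polynomial by its coefficient of the lowest power of $x_{i,j}$ which survives the substitution. In the coordinates $\sum_jn_jx_{i,j},x_{i,2},\ldots,x_{i,M}$ the variable $x_{i,j}$ has weight $0$, so this does not lower the index. Then put $x_{i,1}=c_i$ and $x_{i,2}=1$. Doing this for every $i$, and using homogeneity, we obtain $P_2\in\Z[t,X_1,c_1,\ldots,X_m,c_m]$ with $\|P_2\|\leq\|P_1\|$. After the substitution, with $c_i=\xi_i+u_i$, it is non-zero and has index greater than $1$.

\medskip\noindent{\bf Step 3:} Passing to independent coordinates.

Let $\mathcal A$ be the algebra over $\Q(t,U_1,c_1,\ldots,U_m,c_m)$ generated by the $X_i^{(j)}$, subject to the relations $E_j(t,U_i,X_i^{(j)})=0$. Its dimension is bounded independently of $z$. In the monomial basis, multiplication by $g(t,U_i)X_i^{(j)}$ has entries in $\Z[t,U_i]$. Their degrees are bounded independently of $z$, and their norms are bounded in terms of $z$.

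It follows that $P_3=P_2\prod_ig(t,U_i)^{\lceil\kappa d_i\rceil}$ acts on $\mathcal A$ by a matrix of integer polynomials. The coefficients of its characteristic polynomial $\chi$ have degree $O(L)$ in $t$, degree $O(d_i)$ in block $i$, and norm at most $\exp(O(L)+O_z(d_1))$. This is $\exp(O(L))$ uniformly in $z$, since $L/d_1$ is large in terms of $z$.

Our substitution maps $\mathcal A$ to a field of meromorphic germs, in which $\chi(P_3)=0$ and $P_3\neq0$. Let $R$ be the last non-zero coefficient of $\chi$. In this field, $R$ is the product of $P_3$ and a holomorphic germ. Hence $R$ has index greater than $1$, which contradicts Lemma \ref{lemR}. \qed

\section{Main part of the proof}\label{sec4}

\subsection{Setting and choice of parameters}

Let $C_1$ be as in \eqref{eqY}, and let $\gamma,C_2$ be as in Lemma \ref{lemH}. Put $C_3=2C_2+1$ and $C_4=\lceil2C_3/\delta\rceil$. Fix $m$ so large that
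\begin{equation}\label{eqm}
3[\K:\Q]\,C_4\,m\exp\Big(-\frac{\gamma^2m}{32C_2^2}\Big)\leq\frac12,\qquad\frac{\gamma m}2>2C_1+2C_3+3.
\end{equation}
Below, $c$ denotes constants which may depend on $m$, but not on $z$ or on the forms $L_j$. The bound $b_0$ is chosen large in terms of these constants.

Suppose that the conclusion of Theorem \ref{th2} fails for some $z$ with $b\geq b_0$ and some $L_1,\ldots,L_n$. Lemma \ref{lemH} provides $p$, $M$ and $\bM$. Choose $m$ admissible values $q_1,\ldots,q_m$ of $q$, with associated data $\mu_{i,J}$, $h_{i,l}$, $\calH_i$. We take $q_1$ and the ratios $q_{i+1}/q_i$ large in terms of $m$, $z$ and the $L_j$. Then we take an integer $L\geq q_m$ and put
$$H=L\log b,\qquad d_i=\lceil H/q_i\rceil,\qquad T=C_4mL,\qquad\tau_i=\lceil2C_4L/d_i\rceil.$$
Thus $H\leq d_iq_i\leq2H$ and $\tau_id_i\leq3C_4L$. The ratios $L/d_1$ and $d_i/d_{i+1}$ are as large as we please. In particular, any factor $C^{d_1+\cdots+d_m}$ with $C$ depending on $z$ and the $L_j$ is at most $e^L$.

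\subsection{A non-explicit polynomial}

Write each coefficient of the $L_j$ as a rational combination of $1$ and the $f_k(z)$. Replace $f_k(z)$ with $F_k(t,X_i)$, keeping only the powers of $t$ below $\tau_i$, and take the $p$-th exterior power of the resulting matrix. We obtain a matrix $\bM_i(t,X_i)$ of polynomials over $\K$, of degree at most $n$ in $X_i$.

Put $B_0=mN^2nM$. We look for $P\in\Z[t,X_1,\ldots,X_m,x_1,\ldots,x_m]$ of degree less than $L$ in $t$, of degree less than $B_0d_i$ in each entry of $X_i$, and homogeneous of degree $d_i$ in $x_i$. Using adjugate matrices and new vectors of variables $\zeta_i$, define
$$Q(t,X,\zeta_1,\ldots,\zeta_m)=P\big(t,X,\adj(\bM_1)\zeta_1,\ldots,\adj(\bM_m)\zeta_m\big).$$
By homogeneity,
\begin{equation}\label{eqPQ}
Q(t,X,\bM_1x_1,\ldots,\bM_mx_m)=P(t,X,x)\prod_{i=1}^m(\det\bM_i)^{d_i}.
\end{equation}
Call a monomial $\zeta^\beta$ of multidegree $(d_1,\ldots,d_m)$ {\em bad} if $\sum_{i,J}\beta_{i,J}\mu_{i,J}\geq\gamma mH/2$.

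\begin{Lem}\label{lemP}
There is a non-zero $P$ as above, with $\|P\|,\|Q\|\leq e^{cL}$, such that the coefficient in $Q$ of every bad monomial is divisible by $t^T$.
\end{Lem}

\begin{proof}
For a uniformly random $\beta$, the $m$ sums $\sum_J\beta_{i,J}\mu_{i,J}$ are independent. They have mean $0$ and absolute value at most $2C_2H$, by \eqref{eqH}. Hoeffding's inequality \cite{Ho} shows that the proportion of bad monomials is at most $\exp(-\gamma^2m/(32C_2^2))$.

The degree of $Q$ in each entry of $X_i$ is less than $(B_0+nM)d_i$. So $Q$ has at most $(1+nM/B_0)^{mN^2}\leq3$ times as many possible monomials in $X$ as $P$. Each vanishing coefficient of $Q$ gives $[\K:\Q]$ equations over $\Q$, and $T/L=C_4m$. By \eqref{eqm}, there are at most half as many equations as unknowns.

The truncated series in $\bM_i$ have a common denominator at most $C^{\tau_i}$, and all their conjugates have norm at most $C^{\tau_i}$. Since $\tau_id_i\leq3C_4L$, the equations can be written with integer coefficients bounded by $e^{cL}$. Siegel's lemma gives $P$, and the bound on $\|Q\|$ follows.
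\end{proof}

\subsection{A non-zero rational number}

We have $d_ih(\calH_i)\geq\gamma H=\gamma L\log b$. Thus Proposition \ref{prop} applies if $b_0$ is large enough. Make the substitution \eqref{eqx} in \eqref{eqexp}, with the integer vectors $h_{i,l}$. Let $\Xi\neq0$ be the coefficient of a monomial $w^j\Lambda^\alpha u^k\sigma^\nu$ of least weight. Then
\begin{equation}\label{eqwt}
\frac jL+\sum_{i=1}^m\frac{|\alpha_i|+k_i}{d_i}\leq\ind_0P+1.
\end{equation}
The weight of $\Lambda^\alpha$ is at least $\ind_0P$, so that $j\leq L$.

In block $i$, discard from $Y(z+w)$ the terms $Y_lw^l$ with $l>L/d_i$. This amounts to changing $\Lambda_i$ by terms of weight greater than $1/d_i$. Coefficients of least weight, and in particular $\Xi$, are therefore unchanged. Now \eqref{eqY} shows that
$$b^LB^j\prod_{i=1}^mD_{\lfloor L/d_i\rfloor}^{N^2B_0d_i}\cdot\Xi\in\Z.$$
Hence
\begin{equation}\label{eqlow}
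\log|\Xi|\geq-(C_1+1)H-cL.
\end{equation}

\subsection{Upper bound for this number}

For a power series in $w,\Lambda,u,\sigma$, let $\mathcal N$ be the sum of the absolute values of its terms at the point where
$$w=b^{-C_1-1},\qquad\sigma_{i,l}=1,\qquad u_i\mbox{ and the entries of }\Lambda_i\mbox{ equal }\rho_i:=e^{-C_3q_i}.$$
This norm is submultiplicative. By \eqref{eqY}, the entries of $Y(z+w)$ have norm at most $2$. Moreover $\mathcal N(z+w)\leq2|z|\leq2b^{-\delta}\leq b^{-\delta/2}$. In this subsection the constants in $\ll$ may depend on $z$ and the $L_j$.

For large $b$, the part of $\varphi(z+w)$ discarded in the definition of $\bM_i$ has norm $\ll b^{-\delta\tau_i/2}\leq\rho_i$. By \eqref{eqF}, the entries of
\begin{equation}\label{eqMM}
\bM_i\big(z+w,Y(z+w)+\Lambda_i\big)-\bM
\end{equation}
therefore have norm $\ll\rho_i$. By \eqref{eqH}, the coordinates of $x_i$ in \eqref{eqx} have norm $\ll e^{C_2q_i}$. Put $\hat\zeta_i=\bM_i(z+w,Y(z+w)+\Lambda_i)\,x_i$. Then
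\begin{equation}\label{eqzeta}
\mathcal N(\hat\zeta_{i,J})\ll e^{\mu_{i,J}-\gamma q_i}+\rho_ie^{C_2q_i}\ll e^{\mu_{i,J}-\gamma q_i}.
\end{equation}

Let $Q_{\alpha'}=\partial_X^{\alpha'}Q/\alpha'!$, and let $\hat Q_{\alpha'}$ be its value at $t=z+w$, $X_i=Y(z+w)$, $\zeta_i=\hat\zeta_i$. By \eqref{eqzeta}, a monomial $\hat\zeta^\beta$ which is not bad has norm at most $e^{L-\gamma mH/2}$. A bad one has norm at most $e^{L+2C_2mH}$, but by Lemma \ref{lemP} it comes with a factor $(z+w)^T$, of norm at most $b^{-\delta T/2}\leq e^{-C_3mH}$. Hence
\begin{equation}\label{eqQ}
\mathcal N(\hat Q_{\alpha'})\leq e^{cL-\gamma mH/2}.
\end{equation}

All monomials in $\Lambda$ which occur in \eqref{eqexp} have weight at least $\ind_0P$. By the definition of $Q$, the same holds for $Q(z+w,Y(z+w)+\Lambda,\zeta)$. So $\hat Q_{\alpha'}=0$ unless $\Lambda^{\alpha'}$ has weight at least $\ind_0P$.

After our substitutions, the left hand side of \eqref{eqPQ} is $\sum_{\alpha'}\Lambda^{\alpha'}\hat Q_{\alpha'}$. Since $\Xi$ has least weight, the coefficient of $w^j\Lambda^\alpha u^k\sigma^\nu$ on the right hand side is $\Xi\prod_i\det\bM_i(z,I)^{d_i}$. The last product has modulus at least $e^{-L}$, because \eqref{eqMM} is small and $\det\bM\neq0$.

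On the left hand side we get at most $e^{cL}$ contributions. Each is the coefficient of $w^j\Lambda^{\alpha-\alpha'}u^k\sigma^\nu$ in a non-zero $\hat Q_{\alpha'}$. By \eqref{eqwt} this monomial has weight at most $1$, so its norm is at least $b^{-(C_1+1)L}e^{-2C_3H}$. Using \eqref{eqQ} we obtain
\begin{equation}\label{equp}
\log|\Xi|\leq-\frac{\gamma m}2H+(C_1+1+2C_3)H+cL.
\end{equation}

\subsection{End of the proof}

Compare \eqref{eqlow} with \eqref{equp}, and divide by $H=L\log b$. We get
$$\frac{\gamma m}2\leq2C_1+2C_3+2+\frac{2c}{\log b}.$$
This contradicts \eqref{eqm} as soon as $\log b_0\geq2c$, and Theorem \ref{th2} is proved.

\bigskip

Let us deduce Corollary \ref{cor}. Take $b$ so large that Theorem \ref{th2} holds with $\eps/2$ for all $n\leq r+1$. Put $\theta(x)=x_0+\sum_kx_kf_k(z)$. Suppose that the inequality fails for infinitely many $x$. Let $S$ be a subspace of $\Q^{r+1}$, of least dimension $n$, which contains infinitely many of them. Since $\theta$ vanishes at no non-zero rational point, we have $n\geq2$.

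The forms $\theta,x_1,\ldots,x_r$ are independent. So $\theta$ and some $n-1$ of the coordinates $x_1,\ldots,x_r$ restrict to independent forms on $S$. At our solutions, the product of these $n$ forms has modulus less than $\|x\|^{-\eps}$. Apply Theorem \ref{th2} in a basis of $S\cap\Z^{r+1}$. It gives a proper subspace of $S$ containing infinitely many solutions, a contradiction. The last assertion of Corollary \ref{cor} is the case $r=1$.

\subsection{The case of polylogarithms: proof of Theorem \ref{th1}}

The vector $(1,\Li_1,\ldots,\Li_s)$ consists of $G$-functions and satisfies a differential system over $\Q(t)$. The functions $\Li_1,\ldots,\Li_s$ are algebraically independent over $\C(t)$ (see \cite{MPH}). The proof of \eqref{eqpsi} therefore applies to this vector, with $\psi_j=\Li_j$. It shows that for $z\in\Zd$ with $b$ large, no non-zero integer polynomial of degree at most $s$ vanishes at $(\Li_1(z),\ldots,\Li_s(z))$.

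The first assertion of Theorem \ref{th1} is now Corollary \ref{cor} for $\Li_1,\ldots,\Li_s$. The second follows from Corollary \ref{cor} for $\Li_k,\Li_k^2,\ldots,\Li_k^d$.

\end{document}
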